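# Kappa classes are almost independent up to two thirds of the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degree $d$ part of the tautological ring of $\mathcal M_g$ has dimension asymptotic to the partition number $p(d)$, uniformly for $d\le(\frac23-\varepsilon)g$. This range is about twice the stable range and extends well past the middle degree. In it, the Faber–Zagier conjecture predicts the correct dimensions up to a relative error $\exp(-c\sqrt d)$. Between the degrees $(\frac12+\varepsilon)g$ and $(\frac23-\varepsilon)g$, the kernel of Faber's pairing is asymptotically the whole tautological group. The proof builds homology classes on $\mathcal M_g$ from universal identities for cohomological field theories.

## Introduction

### Overview of Results

Let $R^*(\mathcal M_g)$ be the subring of the rational Chow ring generated by the $\kappa$ classes, and let $RH^*(\mathcal M_g)$ be its image in cohomology. There are $p(d)$ monomials of degree $d$ in the $\kappa$ classes. Our main result says that the relations among them remain scarce until the degree reaches two thirds of the genus.

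**Theorem 6.3.** *For every $\varepsilon>0$ there is $c>0$ such that, for all sufficiently large $d$ and all $g\ge(\frac32+\varepsilon)d$,*
$$\big(1-\exp(-c\sqrt d)\big)\,p(d)\ \le\ \dim RH^d(\mathcal M_g)\ \le\ \dim R^d(\mathcal M_g)\ \le\ p(d).$$

Faber's pairing $R^d\times R^{g-2-d}\to R^{g-2}\cong\mathbb Q$ has rank at most $p(g-2-d)$. Past the middle degree, it therefore sees almost nothing.

**Corollary 6.4.** *For large $g$ and $(\frac12+\varepsilon)g\le d\le(\frac23-\varepsilon)g$, the kernel of Faber's pairing on $R^d(\mathcal M_g)$ has dimension at least $(1-\exp(-c\sqrt g))\,p(d)$. The Gorenstein quotient accounts for a fraction at most $\exp(-c\sqrt g)$ of the total dimension of $R^*(\mathcal M_g)$.*

Lower bounds require homology classes. A homology class on $\mathcal M_g$ is recorded by its **kappa potential**, the polynomial obtained by integrating $\exp(\sum s_i\kappa_i)$ over it. We call a polynomial **$g$-admissible** (Def. 5.1) if it satisfies certain linear conditions, of the same shape as the Faber–Zagier relations. Products of admissible polynomials are realized by actual cycles, at a small cost in genus.

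**Theorem 6.1.** *Let $F_i$ be $g_i$-admissible of degree $d_i\le K$, with $2g_i\ge3d_i$, and put $d=\sum d_i$. Then $\prod F_i$ is the kappa potential of a homology class on $\mathcal M_g$ for every $g\ge\sum g_i+C\sqrt{Kd}$, where $C$ is an absolute constant.*

The proof runs as follows. Gluing at the marked point makes $\bigoplus_gH_*(\overline{\mathcal M}_{g,1})$ a ring. An admissible polynomial defines an element of its localization at the class $\sigma$ of a point in genus one, and the task is to remove the denominator. We give a cycle of genus $g$ and dimension $d$ the weight $2g-3d$. Two small cycles, $\sigma$ and a genus zero four-point class $Q$, are each able to clear the denominator. We show that the result can always be written so that all of its positive weight is again carried by $\sigma$ and $Q$. The operation can therefore be repeated as long as the weight stays positive, that is, as long as $d<2g/3$.

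### Context, Connections and Motivation

Blankers and Cavalieri [BC1] compare cycles of $\psi$ classes on Hassett spaces through graph formulas and changes of variables, and they ask how these structures relate to the action of $R$-matrices. For infinitesimal weights, their cycles push forward to the $\kappa$ monomials [BC2], and their change of variables becomes (1.4) below, up to signs. The basic question left by any such graph formula is how many linear relations hold among the resulting classes. For $\kappa$ monomials on $\mathcal M_g$ this question goes back to Mumford.

There are no relations in the stable range, roughly $d\le g/3$ [Ha, Bo, MW]. The ring vanishes above degree $g-2$ and is one-dimensional in that degree [Lo1, Fa]. Faber [Fa] conjectured that it is Gorenstein, and verified this for $g\le23$. Pandharipande and Pixton [PP] proved the Faber–Zagier relations and conjectured that there are no others.

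Pixton [Pi] recently disproved the Gorenstein conjecture in genus 25, using a computer search for a class of dimension 12 that vanishes on the boundary. He reports that the same search works for $g=27,29$ at $d=(g-1)/2$, and finds nothing in higher degree. Apart from these examples, the lower bounds in the literature outside the stable range come from Faber's pairing.

Theorem 6.3 is asymptotic: we do not prove the Faber–Zagier conjecture itself, and we make no claim for $d\ge2g/3$. The constant $2/3$ is nevertheless the natural one. The Faber–Zagier relations in degree $d$ are indexed by partitions of size less than $3d-g$ with no part congruent to $2$ modulo $3$. Their number reaches the growth rate of $p(d)$ exactly at $d=2g/3$.

Several earlier ideas enter the proof. Classes with vanishing boundary restrictions are the standard means of detecting classes on $\mathcal M_g$ [Fa, Pi]. Inverting the handle in order to use stable cohomology is Teleman's method [Te]. Relations were obtained from the cancellation of poles at a cubic singularity in [PPZ], and Janda [Ja] showed that this singularity is universal. Our use of Getzler's relation is a cycle-level counterpart of Hertling's observation that genus one regularity excludes the caustics $I_2(m)$ with $m>3$; see [Ja, §2.2]. The identities for double ramification cycles are those of [BSSZ, Bu].

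## 1. Preliminaries on $\overline{\mathcal M}_{g,n}$

Coefficients are rational. A class in $H_i$ has **dimension** $i/2$. We use the Arbarello–Cornalba $\kappa$ classes, which restrict additively to the boundary. The letter $C$ denotes a positive absolute integer constant that may change from line to line.

We need two facts about cohomology.

**(P1)** The kernel of $H^*(\overline{\mathcal M}_{g,n})\to H^*(\mathcal M_{g,n})$ is spanned by push-forwards under the gluing maps of the boundary divisors [De, Cor. 8.2.8].

**(P2)** If $g\ge3d+3$, then $H^{\le2d}(\mathcal M_{g,n})$ is spanned by monomials in $\kappa$ and $\psi$ classes [Ha, Bo, MW, Lo2].

For $g\ge1$ let $B_g=\lambda_g\,\mathrm{DR}_g(1,-1)\in H_{2g-2}(\overline{\mathcal M}_{g,2})$. It is symmetric in the two markings. It restricts to $B_{g_1}\otimes B_{g_2}$ on the divisors that separate the markings. It restricts to zero on all other divisors, because $\lambda_g$ vanishes outside compact type and $\mathrm{DR}_h(0)\lambda_h=\pm\lambda_h^2=0$ for $h\geq1$.

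Write $\circ$ for gluing the second marking of one class to the first marking of another. Let $\pi$ forget a third marking, and put $\pi^*B_0=[\overline{\mathcal M}_{0,3}]$. Multiplying [BSSZ, Theorems 4 and 5] by $\lambda_g$ gives, with $g_1+g_2=g$,
$$g\,\psi_1B_g=\sum_{g_1,g_2\ge1}g_2\,B_{g_1}\circ B_{g_2},\tag{1.1}$$
$$\psi_1\,\pi^*B_g=\sum_{g_1\ge1,\ g_2\ge0}B_{g_1}\circ\pi^*B_{g_2}.\tag{1.2}$$
The double ramification hierarchy of the trivial theory is KdV [Bu, §4.3.1], and the $g$-th KdV flow has a nonzero linear term. Hence
$$\int_{B_g}\kappa_{g-1}=\int_{\mathrm{DR}_g(1,-1,0)}\lambda_g\psi_3^g\ne0.\tag{1.3}$$

**Definition 1.1.** A **test theory** is a cohomological field theory (CohFT) $\Omega=R.\mathsf T.\Omega^0$ on a complex vector space $(V,\eta)$, together with a chosen primitive idempotent. Here $\Omega^0$ is a semisimple topological theory, $\mathsf T\in z^2V[[z]]$ is any translation, and $R$ is an $R$-matrix. No unit is required.

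Let $1/\sigma$ be the norm of the chosen idempotent, and let $\mathsf T_1$ be the corresponding coordinate of $\mathsf T$. In Givental's graph sum, a vertex colored by this idempotent carries the class $\exp(\sum s_i\kappa_i)$, where $\exp(-\sum s_iz^i)=1-\mathsf T_1(z)/z$. We put
$$f(z)=1+\sum_{k\ge1}f_kz^k=\exp\Big(-\sum_{i\ge1}s_i(-z)^i\Big).\tag{1.4}$$
Thus $\mathbb Q[s_1,s_2,\dots]=\mathbb Q[f_1,f_2,\dots]$, graded by $\deg s_k=\deg f_k=k$.

The theory has a flat unit $\mathbf 1$ when $\mathsf T=z(\mathbf 1-R^{-1}\mathbf 1)$. In that case its shifts by a formal vector $t$ are of the same type, with product $*_t$. Moreover, the columns of $R\exp(\mathbf u/z)$ solve $z\partial_x\Psi=x*_t\Psi$, where $\mathbf u$ is the diagonal matrix of canonical coordinates ([Gi, Te]; see [Ja, §3.2]). Pairing the chosen column with $\mathbf 1$ gives
$$z\,\partial_x\partial_yI=\partial_{x*_ty}I,\qquad I=\exp(u/z)\,\sigma^{-1/2}f.\tag{1.5}$$

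**Remark 1.2.** Every test theory is a limit of restrictions of theories with a flat unit. Adjoin an orthogonal idempotent $Mv$ with $\eta(v,v)=1$. Replace $R$ by $R\exp(\rho/M)$, where $\rho=\beta(z)\eta(v,\cdot)-v\,\eta(\beta(-z),\cdot)$ and $\beta\in zV[[z]]$. As $M\to\infty$, vertices of the new color contribute zero, and the translation tends to $z(\mathbf 1-R^{-1}\mathbf 1+\beta)$. This translation is arbitrary.

## 2. The Universal Cycle Calculus

The identities we need must hold in homology, and not only on test theories. We therefore treat homology classes themselves as the correlators of a universal CohFT.

**Definition 2.1.** For a finite set $I$ of **legs**, let $\mathcal T(I)$ be the homology of the moduli stack of possibly disconnected stable curves marked by $I\sqcup\{0\}$. The marking $0$ is the **root**. We also allow three unstable connected components, each with a point as its moduli space: a rational curve with two markings, a rational curve carrying only the root, and an unmarked curve of genus one.

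Elements of $\mathcal T(I)$ are **tensors**, and **scalars** if $I=\emptyset$. The **product** of two tensors glues their roots to two markings of $\overline{\mathcal M}_{0,3}$, whose third marking is the new root. A **contraction** glues two legs to each other. Rational unstable components are collapsed after gluing.

The product is commutative and associative. A tensor is **unrooted** if its root lies alone on an unstable component. We write tensors as multilinear forms in their legs, and call a tensor with one leg a **vector**. A repeated $\bullet$ or $\star$ denotes a contraction, and $x^n$ inside a bracket denotes $n$ copies of $x$. We use the following tensors.

- $\eta(x,y)$ is the unrooted two-marked rational curve.
- $\langle x_1,\dots,x_n\rangle=[\overline{\mathcal M}_{0,n}]$ and $\langle x_1,\dots,x_n\rangle_1=[\overline{\mathcal M}_{1,n}]$, both unrooted.
- $x*y=\langle x,y,\cdot\rangle$, and $h=\bullet*\bullet$.
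- $\chi(x)$ is the rational curve marked by the root and one leg. Read as a vector, it is called $e$.
- $\sigma=\chi(e)$, which is the class of a point of $\overline{\mathcal M}_{1,1}$.

By the definition of the product, $\chi(x*y)=\chi(x)\chi(y)$; equivalently, $e*x=\chi(x)e$. A rooted tensor can be written $T=T^\flat(e)$, where $T^\flat$ is the unrooted tensor obtained by renaming the root as a leg. We put $\mathcal T_\sigma=\mathcal T[1/\sigma]$.

The **value** of a tensor on a test theory is the integral of $\Omega$ over it, with $e$ equal to $\sigma$ times the chosen idempotent. Values respect products and contractions.

Set
$$Q(x,y)=\langle x,y,e,e\rangle,\qquad N(x,y,v)=\langle x,y,v,e\rangle,\qquad L(x,y)=\chi(x)y+\chi(y)x-x*y.$$
Note that $L(e,y)=\sigma y$ and $L(\bullet,\bullet)=2e-h$. The WDVV relation on the legs $x,y,e,e$, with a nonempty set $J$ of further legs, reads
$$\langle L(x,y),e,e,J\rangle=\sigma\langle x,y,e,J\rangle+\sum\Big(\langle x,y,J_1,\bullet\rangle\langle\bullet,e,e,J_2\rangle-\langle x,e,J_1,\bullet\rangle\langle\bullet,y,e,J_2\rangle\Big).\tag{2.1}$$
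The sum runs over decompositions $J=J_1\sqcup J_2$ into nonempty parts. In particular,
$$Q(L(x,y),v)=\sigma N(x,y,v).\tag{2.2}$$

Two derivations act on tensors. Each commutes with contractions.

**The boundary derivation.** Let $r$ be a formal symmetric 2-tensor, that is, two new symmetric legs. Define $\delta T$ to be the sum of the Gysin pull-backs of $T$ to all boundary divisors, with $r$ placed at the new node, minus the sum of the classes $\psi_i\cap T$ over all markings $i$ of stable components, with $r$ attached at $i$. Divisors are weighted by their automorphisms as usual. The self-intersection formula shows that $\delta$ is a derivation commuting with contractions, and $\delta\sigma=0$. On test theories, $\delta$ is the infinitesimal action of the $R$-matrix $\exp(rz)$.

The terms of $\delta T$ lie in different direct summands. So $\delta T=0$ if and only if all boundary restrictions and all $\psi$-multiples of $T$ vanish. Together with (P1), this gives the following.

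**Lemma 2.2.** *Let $Z\in H_{2d}(\overline{\mathcal M}_{g,1})$ satisfy $\delta Z=0$. Then $Z$ comes from $\mathcal M_{g,1}$ and $\psi\cap Z=0$. Its value on a test theory is $\sigma^g\int_Z\exp(\sum s_i\kappa_i)$.* ∎

**The shift derivation.** For a new leg $x$, put
$$\partial_xT=\pi_x^*T+\sigma^{-1}\,T^\flat\big(Q(x,\cdot)\big).$$
The first term adds the leg $x$ to a stable component in all possible ways. The second term is omitted if $T$ is unrooted. The Leibniz rule is exactly (2.2), so $\partial_x$ extends to $\mathcal T_\sigma$.

These derivations commute. They clearly do so on unrooted tensors, so it suffices to consider $\nu=[\partial_x,\partial_y]\chi$. It satisfies $\nu(L(v,v'))=0$, and taking $v'=e$ gives $\nu=0$.

Hence $T_t=\sum_n\partial_t^nT/n!$ defines a homomorphism to formal series in a vector $t$. The value of $T_t$ is the value of $T$ on the theory shifted by $t$. We write
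$$x*_ty=\sum_{n\ge0}\frac1{n!}\langle x,y,t^n,\cdot\rangle,\qquad U(t)=\sum_{n\ge1}\frac1{n!}(\partial_t^{n-1}\chi)(t),$$
so that $dU=\chi_t$ is a character of $*_t$.

The next two lemmas come from stable cohomology and are proved in Appendix A.1.

**Lemma 2.3.** *If a tensor $T\in\mathcal T$ of dimension at most $d$ vanishes in $\mathcal T_\sigma$, then $\sigma^{3d+3}T=0$.*

Call a tensor **$m$-large** if its pull-back vanishes on every closed stratum, including the whole space, that has a vertex of genus between $1$ and $m-1$.

**Lemma 2.4.** *Let $T\in\mathcal T$ have dimension at most $d$ and no unmarked components. If $T$ is $(3d+3)$-large and has value zero on all test theories, then $T=0$.*

In particular, connected scalars in $\mathcal T_\sigma$ that are killed by $\delta$ are determined by their values.

## 3. Weights and Tame Cycles

**Definition 3.1.** A tensor of dimension $d$, whose connected components have genera $g_i$ and $n_i$ markings counting the root, has **weight**
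$$\mathrm{wt}=1+\sum_i(2g_i-2+n_i)-3d.$$

Weight is additive under products and is preserved by contractions. A class in $H_{2d}(\overline{\mathcal M}_{g,1})$ has weight $2g-3d$. Filling a leg with $e$ raises the weight by one.

**Definition 3.2.** The **pivots** are $\sigma$, $Q(x,y)$, $Q(x,e)$ and $Q(e,e)$. Their weights are $2,1,2,3$.

An element of $\mathcal T_\sigma$ is **tame** if it is a linear combination of contractions of products of pivots and of elements of $\mathcal T$ of weight at most zero. The tame tensors form $\mathcal C$.

A tensor is **rational** if it is built in the same way from $\sigma$ and the classes $\langle x_1,\dots,x_n\rangle$ with $n\ge4$, some of whose legs may be filled with $e$. The rational tensors form $\mathcal C_0$.

Tame tensors have no denominators: they are images of elements of $\mathcal T$. A tame tensor of weight at least $3m$ is a sum of terms each containing at least $m$ pivots. Conversely, a graph of classes is tame if it contains pivots whose total weight is at least the weight of the graph. The class $\mathcal C_0$ is closed under filling legs with $e$.

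**Lemma 3.3.** *Rational tensors are tame.*

*Proof.* The class $\langle x_1,\dots,x_n\rangle$ with $j$ legs filled by $e$ has weight $7-2n+j$. For $n\ge4$, the only cases of positive weight besides the pivots are
$$\langle e^4,x\rangle,\qquad\langle e^5\rangle,\qquad\langle e^6\rangle,$$
of weights $1,2,1$.

Getzler's relation on $\overline{\mathcal M}_{1,4}$ [Ge, Theorem 1.8] expresses $\langle h,x_1,x_2,x_3,x_4\rangle$ as a linear combination of the following classes and their permutations:
$$\langle x_1*x_2,x_3*x_4\rangle_1,\qquad\langle x_1,x_2*(x_3*x_4)\rangle_1,\qquad\langle\bullet\rangle_1\langle\bullet,x_1,x_2,x_3*x_4\rangle,$$
$$\langle x_1*\bullet\rangle_1\langle\bullet,x_2,x_3,x_4\rangle,\qquad\langle\star,\star,x_1,\bullet\rangle\langle\bullet,x_2,x_3,x_4\rangle,\qquad\langle x_1,x_2,\bullet,\star\rangle\langle\bullet,\star,x_3,x_4\rangle.$$
Insert $(e,e,e,x)$ and use $e*y=\chi(y)e$. Every term then contains $\sigma$ or $Q$. If $x=e$, every term contains $\sigma$, or $Q(e,\cdot)$, or two copies of $Q$. So $\langle h,e^3,x\rangle$ and $\langle h,e^4\rangle$ are tame.

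Now contract $x$ with $y$ in (2.1), taking $J=\{e,x\}$ or $J=\{e,e\}$. The same inspection shows that $\langle2e-h,e^3,x\rangle$ and $\langle2e-h,e^4\rangle$ are tame. Hence $\langle e^4,x\rangle$ and $\langle e^5\rangle$ are tame.

Finally, pull Getzler's relation back to $\overline{\mathcal M}_{1,5}$ and fill all five legs with $e$. The resulting identity has weight one. Each term other than $\langle h,e^5\rangle$ contains $\sigma$, $Q$ or $\langle e^4,\cdot\rangle$, so it is tame. The same holds for the right side of the contracted identity (2.1) with $J=\{e,e,e\}$. So $\langle h,e^5\rangle$ and $\langle2e-h,e^5\rangle$ are tame, and therefore so is $\langle e^6\rangle$. ∎

**Lemma 3.4.** *The derivation $D_{x,y}=\partial_{L(x,y)}$ preserves $\mathcal C$. Here each of $x,y$ is a new leg or is $e$. In particular, $\sigma\partial_x$, $\sigma\partial_e$ and $\sigma\partial_h$ preserve $\mathcal C$.*

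*Proof.* By (2.2),
$$D_{x,y}\,e=N(x,y,\cdot),\qquad D_{x,y}\,\sigma=2Q(x,y).\tag{3.1}$$
Together with (2.1), this shows that $D_{x,y}$ sends pivots to rational tensors.

Let $T\in\mathcal T$ have weight at most zero. If $x$ and $y$ are legs, then $D_{x,y}T$ has no denominator by (3.1), and its weight is $\mathrm{wt}(T)-1$. If $y=e$, then
$$D_{x,e}T=\sigma\,\pi_x^*T+T^\flat(Q(x,\cdot)).$$
Both $\pi_x^*T$ and $T^\flat$ have negative weight, and this remains true when $x=e$. So $D_{x,y}T$ is tame in all cases.

For the last claim, use $D_{x,e}=\sigma\partial_x$ and $D_{\bullet,\bullet}=2\partial_e-\partial_h$. ∎

We need one more consequence of WDVV. For a vector $A$, write $e'=N(A,A,\cdot)$ and $N_Av=N(A,v,\cdot)$.

**Lemma 3.5.** *We have*
$$L(e',v)-L(A,N_Av)=Q(A,A)v-Q(A,v)A.\tag{3.2}$$
*Moreover, $Q(x_1,x_2)Q(x_3,x_4)$ is symmetric in its four legs modulo $\sigma\mathcal C_0$.*

*Proof.* The WDVV relation on the legs $y,v,A,e$, with one further leg $A$, is
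$$\chi(A)N(y,v,A)+N(y*v,A,A)=\chi(v)N(y,A,A)+N(y*A,v,A).$$
Read in the leg $y$, it says $\chi(A)N_Av+v*e'=\chi(v)e'+A*N_Av$. This is (3.2), since $\chi(e')=Q(A,A)$ and $\chi(N_Av)=Q(A,v)$.

Apply $Q(\cdot,y)$ to (3.2) and use (2.2). This gives $Q(A,A)Q(v,y)-Q(A,v)Q(A,y)\in\sigma\mathcal C_0$. After polarizing in $A$, each of the three pairings of four legs is congruent to the average of the other two. Hence all three are congruent. ∎

## 4. The Universal Kappa Potential

We now lift the parameters $s_k$ of a test theory to universal scalars. The lift must have a tame numerator, and double ramification cycles provide one.

**Theorem 4.1.** *For each $k\ge1$ there is a connected scalar $s_k\in\sigma^{-Ck}\mathcal C$, of dimension $k$ and weight $-3k$, such that $\delta s_k=0$ and the value of $s_k$ on every test theory is its parameter $s_k$.*

*Proof.* Regard $B=\sum_{g\ge1}q^gB_g$ as an unrooted operator. Let $\theta=\sum_{g\ge1}q^g\theta_g$ be the vector obtained by forgetting one of its markings. A dot denotes $q\,d/dq$.

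*Step 1: a pinwheel formula.* We claim that
$$B(x,y)=\sum_{n\ge1}\frac1{n!}\langle x,y,\theta^n\rangle.\tag{4.1}$$
Pull back (1.1), use $\psi_1\pi^*B_g=\pi^*(\psi_1B_g)+\pi^*B_0\circ B_g$, and compare with (1.2). The result is that $\dot B$ commutes with the operator $M_v=(v*\cdot)+\partial_vB$. Forgetting the input marking in this relation gives
$$\dot B\,(v+\partial_v\theta)=M_v\,\dot\theta.$$
This equation determines $B$ recursively from $\theta$. The right side of (4.1) solves it, because for that operator both sides equal $\dot\theta*_\theta(v+\partial_v\theta)$. This proves (4.1).

*Step 2: an invariant.* By (4.1), $\dot B$ is multiplication by $\dot\theta$ in the product $*_\theta$. Put $u=U(\theta)=\sum_gq^gu_g$. Then
$$\chi_\theta\circ\dot B=\dot u\,\chi_\theta.\tag{4.2}$$
The boundary restrictions of $B_g$ give $\delta B=BrB-r(\psi_1B)-(\psi_2B)r$. By (1.1), the dots of $\psi_1B$ and $\psi_2B$ are $B\dot B$ and $\dot BB$. Hence
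$$\delta\dot B=[\dot B,\ rB-Br].$$
Apply $\delta$ to (4.2) and evaluate on $e_\theta$, which is an eigenvector of the symmetric operator $\dot B$. The commutator contributes zero, and we get $\sigma_\theta\,\delta\dot u=0$. Since $\sigma_\theta$ is invertible, $\delta u_g=0$ for all $g$.

The scalar $u_g$ has genus $g$ and dimension $g-1$. By (4.2), its value on a test theory of rank one is
$$u_g=\sigma^g\int_{B_g}\exp\Big(\sum s_i\kappa_i\Big).\tag{4.3}$$
By Lemma 2.2, this is its value on every test theory. By (1.3), the equations (4.3) for $g\ge2$ can be solved recursively for $s_1,s_2,\dots$. We take the solutions as the definition of the scalars $s_k$. It remains to show that $u_g\in\sigma^{-Cg}\mathcal C$.

*Step 3: the scalar $s_1$.* The boundary points and $\psi$ classes of $\overline{\mathcal M}_{0,4}$ and $\overline{\mathcal M}_{1,1}$ give
$$\delta Q(e,e)=-\sigma^2r(e,e),\qquad\delta Q(\bullet,\bullet)=\sigma r(e,h)-2\sigma r(e,e),\qquad\delta\langle e\rangle_1=\tfrac12r(e,e)-\tfrac1{24}r(e,h).$$
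So $24\sigma^2\langle e\rangle_1+\sigma Q(\bullet,\bullet)+10Q(e,e)$ is killed by $\delta$. It is tame, because $\langle e\rangle_1$ has weight $-1$. Evaluating it in rank one and applying Lemma 2.4 shows that it equals $12\sigma^3s_1$. Therefore $u_2\in\sigma^{-1}\mathcal C$.

*Step 4: tameness.* Write the formal diffeomorphism $t\mapsto t+\theta_t$ as the time-one flow of a vector field $\omega=\sum q^g\omega_g$. Each $\omega_g$ is a combination of iterated derivatives of the $\theta_i$ along one another. So it is an unrooted vector in $\mathcal T$ of genus $g$ and dimension $g-1$, and its weight is $2-g$. We have
$$u=\sum_{n\ge1}\frac1{n!}\,\partial_\omega^{\,n-1}\big(\chi(\omega)\big).\tag{4.4}$$

The vector $\omega_1$ is a multiple of $h$, and $\omega_g$ is tame for $g\ge2$. By Lemma 3.4, every $\sigma\partial_{\omega_g}$ preserves $\mathcal C$.

The scalar $\chi(\omega_1)$ is a multiple of $\sigma$. For $g\ge3$, the scalar $\chi(\omega_g)$ has weight $3-g\le0$. Finally, $\chi(\omega_2)=u_2-\frac12\partial_{\omega_1}\chi(\omega_1)$ lies in $\sigma^{-1}\mathcal C$ by Step 3.

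Each derivation in (4.4) raises the exponent of $\sigma^{-1}$ by at most two. Hence $u_g\in\sigma^{-Cg}\mathcal C$. ∎

Define the universal series $f(z)$ by (1.4), and put
$$G(t)=\exp\Big(\frac{U(t)-\chi(t)}z\Big)\Big(\frac{\sigma_t}\sigma\Big)^{-1/2}f_t(z).$$
Identities for $G$ are shorthand for identities for the power series $z\log G$ in $t$ and $z$.

**Theorem 4.2.** *The series $G$ satisfies*
$$z\,\partial_x\partial_yG+\partial_{L(x,y)}G=\sum_{n\ge1}\frac1{n!}\Big(\langle x,y,t^n,\bullet\rangle\,\partial_\bullet+z^{-1}\langle x,y,t^n,e\rangle\Big)G.\tag{4.5}$$

*Proof.* This is (1.5) for $I=\exp(\chi(t)/z)\,G$. Divide by $G$, and let $T\in\mathcal T_\sigma$ be a Taylor coefficient of the difference of the two sides. Its value is zero on test theories with a flat unit. By Remark 1.2, its value is zero on all test theories.

Fix a large $m$. By Lemma 2.2, each $s_k$ can be written as $\sigma^{-g}Z$, where $g\ge m$ and $Z$ comes from $\mathcal M_{g,1}$. The tensor $T$ is assembled from trees of genus zero vertices and forgetful pull-backs of such classes $Z$, attached to the root through copies of $e$. Multiply $T$ by a high power of $\sigma$, represented by a smooth curve of genus at least $m$ through the root.

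The resulting class is carried by curves whose irreducible components are rational or have genus at least $m$, and whose rational components form a forest. Such curves lie on no closed stratum with a vertex of genus between $1$ and $m-1$. The class is therefore $m$-large, and it vanishes by Lemma 2.4. ∎

## 5. Changes of Variables

Let $\mathbb E_H$ be the formal Gaussian average in a variable $\zeta$, with variance $-z/H$. Put
$$m_0=\mathbb E_H\big[\exp(\zeta^3/3z)\big],\qquad m_1=\mathbb E_H\big[\zeta\exp(\zeta^3/3z)\big].$$
By scaling, $m_0$ and $m_1/H$ are power series in $z/H^3$. Their constant terms are $1$ and $0$.

**Definition 5.1.** Let $F\in\mathbb Q[f_1,f_2,\dots]$ be homogeneous of degree $d\ge1$, and let $g\ge0$. Substitute
$$f=\Big(1+\sum_{i\ge1}\alpha_iz^i\Big)m_0+\Big(\sum_{i\ge0}\beta_iz^i\Big)m_1.\tag{5.1}$$
We call $F$ **$g$-admissible** if $H^gF$ becomes a polynomial in $H$ and the $\alpha_i,\beta_i$.

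Give $\alpha_i$ size $3i$ and $\beta_i$ size $3i+1$. A monomial of size $j$ then appears in $F$ multiplied by $H^{j-3d}$. So $F$ is $g$-admissible exactly when the coefficients of all monomials of size less than $3d-g$ vanish. In particular, every $F$ is $3d$-admissible.

The cubic case controls all one-variable integrals.

**Lemma 5.2.** *Let $F$ be $g$-admissible of degree $d$, and substitute*
$$f=\mathbb E_H\Big[\exp\Big(z^{-1}\sum_{n\ge3}W_n\zeta^n+\sum_{(k,n)\ne(0,0)}b_{k,n}z^k\zeta^n\Big)\Big].\tag{5.2}$$
*Then $H^gF$ is a polynomial in $H$, the $W_n$ and the $b_{k,n}$. Its degree in $H$ is at most $g$. It is homogeneous of degree $2d$ if $H$, $W_n$ and $b_{k,n}$ are given degrees $0$, $n-2$ and $2k+n$.*

*Proof.* The coefficients of $f$ are polynomials in $H^{-1}$, the $W_n$ and the $b_{k,n}$, and the homogeneity follows by scaling $\zeta$. We must show that $H^gF$ has no pole at $H=0$. Only finitely many variables occur, and we may specialize them to complex numbers with $W_3\ne0$.

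By [CFU], there is a change of the variable $\zeta$, holomorphic in $\zeta$ and $H$ near zero, that takes the phase $H\zeta^2/2+\sum W_n\zeta^n$ to the standard cubic. Centering it at the critical point $\zeta=0$ gives the form $H'\zeta^2/2+\zeta^3/3$, where $H'$ is $H$ times a unit.

Divide the new amplitude by $H'\zeta+\zeta^2$ using Weierstrass division, and integrate by parts. Doing this order by order in $z$ replaces the amplitude by one that is linear in $\zeta$. Thus $f$ takes the form (5.1), with $H'$ in place of $H$ and with coefficients holomorphic in $H$. Admissibility finishes the proof. ∎

We now put the universal series $f$ in the form (5.2), with tame numerators.

Let $a$ be a free vector and $\tau$ a variable. Elements of $\mathcal C[a,\tau]$ are polynomials in $\tau$ whose coefficients are tame tensors with some symmetric legs filled by $a$. Let $\mathcal S$ be the ring of scalars in $\mathcal C[a,\tau]$. Put
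$$A=a+\tau e,\qquad\Delta=\sigma-Q(A,A).$$
The constant term of $\Delta$ in $(a,\tau)$ is the unit $\sigma$. Hence $\mathcal T_\sigma[a,\tau][1/\Delta]$ embeds in the power series in $(a,\tau)$. Define
$$\widehat G=\exp\big(\tfrac z2\partial_A^2\big)G.$$

Give $t$ degree one and $z$ degree two. The lowest part of $z\log G$ is $Q(t,t)/2\sigma$. By Wick's formula, $z\log\widehat G$ is a sum over connected graphs whose vertices are Taylor coefficients of $z\log G$. Summing chains of bivalent vertices gives the propagator $(1-Q(A,A)/\sigma)^{-1}=\sigma/\Delta$, and each degree then receives finitely many graphs. In particular,
$$z\log\widehat G(\zeta A)=-\frac z2\log\frac\Delta\sigma+\Big(\frac\sigma\Delta-1\Big)\frac{\zeta^2}2+\sum_{n\ge3}W_n\zeta^n+\sum_{(k,n)\ne(0,0)}b_{k,n}z^{k+1}\zeta^n,$$
which defines $W_n$ and $b_{k,n}$. Inverting the transform gives $f=G(0)=\mathbb E_1[\widehat G(\zeta A)]$. This is (5.2) with
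$$H=\sigma/\Delta.\tag{5.3}$$

The next two lemmas show that the new variables have no poles in $\sigma$. Let $\varphi(x)=z\,\partial_x\log\widehat G$, and let $\varphi_m$ be its part of degree $m\ge1$.

**Lemma 5.3.** *The coefficients of $\varphi_m$ lie in $\Delta^{-(2m-1)}\mathcal C_0[a,\tau]$.*

*Proof.* The transform replaces $t$ by $\hat t=t+zA\partial_A$ in (4.5). Put
$$L_A(x,y)=L(x,y)-N(x,y,A)A,$$
$$\mathcal E(x,y)=\sum_{n\ge1}\frac1{n!}\langle x,y,\hat t^{\,n},\bullet\rangle\,\partial_\bullet+\sum_{n\ge2}\frac{z^{-1}}{n!}\langle x,y,\hat t^{\,n},e\rangle.$$
The transformed equation is
$$\varphi(L_A(x,y))=N(x,y,t)+\widehat G^{-1}\big(-z^2\partial_x\partial_y+z\,\mathcal E(x,y)\big)\widehat G.\tag{5.4}$$

The operator on the right is a sum of words of length at least two in $t$ and $z\partial$, with rational coefficients in the sense of Definition 3.2. So the degree $m$ part of the right side is a polynomial in the coefficients of $\varphi_1,\dots,\varphi_{m-1}$. In each of its monomials the indices add up to at most $m$, and equality forces at least two factors.

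From (3.2), $L(e,v)=\sigma v$, and $N(e',v,A)=N(A,N_Av,A)$, we obtain
$$L_A(e,v)-L_A(e',v)+L_A(A,N_Av)=\Delta\,v.$$
Take the corresponding combination of the equations (5.4). Its left side is $\Delta\varphi(v)$. The substitutions on the right side preserve $\mathcal C_0[a,\tau]$. The lemma follows by induction on $m$. ∎

This controls every $W_n$, and every $b_{k,n}$ with $n\ge1$. The constants $b_{k,0}$ need a separate argument.

**Lemma 5.4.** *For $k\ge1$ we have $b_{k,0}\in\Delta^{-Ck}\mathcal S$.*

*Proof.* Write $b=b_{k,0}$. By Wick's formula, $b-[z^k]\log f$ is a sum over graphs with at most $Ck$ edges. Their vertices are coefficients of $z\,\partial\log G$, of total degree at most $Ck$. Theorem 4.1, together with Lemma 5.3 for $A=0$, gives
$$b\in(\sigma\Delta)^{-Ck}\mathcal S.\tag{5.5}$$

Let $Y=D_{A,A}$, acting trivially on $a$ and $\tau$. It preserves $\mathcal S$ by Lemma 3.4. By (3.1), $Y\sigma=2Q(A,A)$ and $YA=\tau e'$. Applying $Y$ to the coefficients of $G$ gives
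$$YG=\big(\partial_{L(A,A)}-z^{-1}N(A,A,t)+Q(A,A)/\sigma\big)G.$$
Eliminate the first two terms with (4.5), and transform. We get
$$Y\widehat G=\big(-z\partial_A^2+\mathcal E(A,A)+\tau z\,\partial_A\partial_{e'}+Q(A,A)/\sigma\big)\widehat G.$$
Divide by $\widehat G$, set $t=0$, and take the coefficient of $z^k$. The last term does not contribute. Lemma 5.3 gives
$$Yb\in\Delta^{-Ck}\mathcal S.\tag{5.6}$$

Choose $n=Ck$ large enough for both (5.5) and (5.6). Write $X(\rho)=\exp(\rho Y)X$, and work modulo $\rho^{2n+1}$. Each application of $Y$ raises the exponent of $\Delta^{-1}$ by at most one. So $b(\rho)-b$ and $\sigma(\rho)^nb(\rho)$ have coefficients in $\Delta^{-3n}\mathcal S$. The same then holds for $\sigma(\rho)^nb$, and it holds for $\sigma^nb$ by (5.5).

Every term in the binomial expansion of $(\sigma(\rho)-\sigma)^{2n}$ is divisible by $\sigma(\rho)^n$ or by $\sigma^n$. Taking the coefficient of $\rho^{2n}$ shows that $Q(A,A)^{2n}b\in\Delta^{-3n}\mathcal S$. Finally, every term of $\Delta^{3n}=(\sigma-Q(A,A))^{3n}$ is divisible by $\sigma^n$ or by $Q(A,A)^{2n}$. Hence $\Delta^{6n}b\in\mathcal S$. ∎

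**Theorem 5.5.** *Let $F$ be $g$-admissible of degree $d$, and let $S=\sigma^gF(f)\in\mathcal T_\sigma$. Then the product of $S$ with any $Cd$ pivots is tame.*

*Proof.* By (5.3), $S=\Delta^g\cdot H^gF(f)$, and $\Delta^gH^j\in\mathcal S$ for $0\le j\le g$. Lemmas 5.2–5.4 give $\Delta^mS\in\mathcal S$ for some $m=Cd$. By Theorem 4.1, we may also assume that $\sigma^mS$ is tame.

The part of $\Delta^mS$ of top degree in $(a,\tau)$ is $\pm Q(A,A)^mS$. Let $\Sigma$ be the symmetrization of $Q^{\otimes m}$ in all $2m$ legs. Then $\Sigma\,S$ is tame, and it remains tame when any of its legs are filled with $e$.

By Lemma 3.5, for $n\ge m$ the difference $Q^{\otimes n}-\Sigma\otimes Q^{\otimes(n-m)}$ is a sum of terms of the form $\sigma\cdot(\text{rational})\otimes Q^{\otimes(n-2)}$. Iterating this $m$ times writes $Q^{\otimes3m}$ as a sum of rational multiples of $\Sigma$ and of $\sigma^m$. This description survives filling legs with $e$.

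A product of $4m$ pivots contains $m$ copies of $\sigma$ or $3m$ copies of $Q$. In either case its product with $S$ is tame, by Lemma 3.3. ∎

## 6. Cycles on $\mathcal M_g$

**Theorem 6.1.** *Let $F_1,\dots,F_r$ be polynomials such that $F_i$ is $g_i$-admissible of degree $d_i\le K$ and $2g_i\ge3d_i$. Put $d=\sum d_i$. For every $g\ge\sum g_i+C\sqrt{Kd}$, there is a class $Z\in H_{2d}(\mathcal M_g)$ with*
$$\int_Z\exp\Big(\sum s_i\kappa_i\Big)=F_1(f)\cdots F_r(f).$$

*Proof.* We may assume $K\le d$. Put $S_i=\sigma^{g_i}F_i(f)$. This scalar has weight $2g_i-3d_i\ge0$. By Theorem 5.5, there is $m=CK$ such that each $S_i$ becomes tame after multiplication by any $m$ pivots.

Let $X$ be a tame scalar of weight at least $3m$. Each of its terms contains $m$ pivots. Multiply these pivots by $S_i$, and contract the resulting tame tensor with the rest of the term. This shows that $S_iX$ is tame, and its weight is again at least $3m$. Starting from $X=\sigma^{2m}$, we conclude that
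$$\sigma^{2m}\prod_{i\in J}S_i\quad\text{is tame for every }J\subset\{1,\dots,r\}.$$
In particular, this scalar is the image of some $Z_J\in\mathcal T(\emptyset)$. Discarding the summands with unmarked components, we may take $Z_J$ to be a homology class on a single $\overline{\mathcal M}_{g',1}$.

Split the indices into at most $\sqrt{d/K}+1$ blocks $J$, each of total degree at most $2\sqrt{Kd}$. By Theorem 4.1, each $\delta Z_J$ vanishes in $\mathcal T_\sigma$. By Lemma 2.3, one power $\sigma^M$ with $M\le C\sqrt{Kd}$ kills all the $\delta Z_J$. The Leibniz rule now gives
$$\delta\Big(\sigma^M\prod_JZ_J\Big)=0\quad\text{in }\mathcal T.$$
The genus of this class is at most $\sum g_i+C\sqrt{Kd}$, and we multiply by a further power of $\sigma$ to reach genus $g$. By Lemma 2.2, the result comes from $\mathcal M_{g,1}$, is killed by $\psi$, and has the required potential. The $\kappa$ classes of $\overline{\mathcal M}_{g,1}$ differ from their pull-backs from $\overline{\mathcal M}_g$ by powers of $\psi$. So we may take $Z$ to be its push-forward to $\mathcal M_g$. ∎

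The remaining ingredient is combinatorial, and is proved in Appendix A.2.

**Lemma 6.2.** *Fix $0<\varepsilon<1$ and a sufficiently small $\rho>0$. There is $c>0$ such that the following holds for all large $d$. Consider the products $F_1\cdots F_r$ of degree $d$ in which $F_i$ is $g_i$-admissible of degree $d_i\le\rho d$, with*
$$2g_i\ge3d_i,\qquad\sum g_i\le\big(\tfrac32+3\varepsilon\big)d.$$
*They span a space of dimension at least $(1-\exp(-c\sqrt d))\,p(d)$.*

**Theorem 6.3.** *For every $\varepsilon>0$ there is $c>0$ such that, for all sufficiently large $d$ and all $g\ge(\frac32+\varepsilon)d$,*
$$\big(1-\exp(-c\sqrt d)\big)\,p(d)\le\dim RH^d(\mathcal M_g)\le\dim R^d(\mathcal M_g)\le p(d).$$

*Proof.* We may assume $\varepsilon<1$. The dimension of $RH^d(\mathcal M_g)$ is the dimension of the space of kappa potentials of classes in $H_{2d}(\mathcal M_g)$. Apply Lemma 6.2 with $\varepsilon/4$ in place of $\varepsilon$, and with $\rho$ so small that $C\sqrt\rho\le\varepsilon/4$. By Theorem 6.1 with $K=\lfloor\rho d\rfloor$, all the products in that lemma are kappa potentials on $\mathcal M_g$. This gives the first inequality. The other two hold by definition. ∎

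**Corollary 6.4.** *Fix $\varepsilon>0$. There is $c>0$ such that, for large $g$ and $(\frac12+\varepsilon)g\le d\le(\frac23-\varepsilon)g$, the kernel of Faber's pairing on $R^d(\mathcal M_g)$ has dimension at least $(1-\exp(-c\sqrt g))\,p(d)$. Moreover,*
$$\log\dim R^*(\mathcal M_g)\ge\Big(\frac{2\pi}3-o(1)\Big)\sqrt g,$$
*whereas the logarithm of the dimension of the Gorenstein quotient is at most $(\pi/\sqrt3+o(1))\sqrt g$.*

*Proof.* The pairing has rank at most $\min(p(d),p(g-2-d))$. Combine this with Theorem 6.3 and the Hardy–Ramanujan estimate $\log p(d)\sim\pi\sqrt{2d/3}$. ∎

## Appendix A. Proofs of technical results

### A.1. Lemmas 2.3 and 2.4

*Proof of Lemma 2.3.* Only the connected component containing the root matters, and we may assume that it is stable. Multiplication by $\sigma^m$ is push-forward under a map
$$j_m:\overline{\mathcal M}_{g,n}\to\overline{\mathcal M}_{g+m,n},$$
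which attaches a fixed smooth two-pointed curve of genus $m$ at the root. Let $m=3d+3$. It suffices to show that, in degrees at most $2d$, the image of $j_m^*$ is contained in the image of $j_{m+M}^*$ for every $M\ge0$.

Apply (P1) and (P2) repeatedly to the vertex containing the root. In these degrees, $H^*(\overline{\mathcal M}_{g+m,n})$ is then spanned by two kinds of classes.

1. Push-forwards from strata whose root vertex has genus less than $m$.
2. Push-forwards from strata whose root vertex has genus at least $m$ and carries a monomial in $\kappa$ and $\psi$ classes. The other vertices carry arbitrary classes.

Classes of the first kind are supported away from the image of $j_m$. Given a class of the second kind, raise the genus of its root vertex by $M$. In the excess intersection formula, the fixed smooth curve always lies in the root vertex and contributes nothing to the $\kappa$ and $\psi$ classes. So the pull-back of the new class under $j_{m+M}$ equals the pull-back of the old class under $j_m$. ∎

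*Proof of Lemma 2.4.* Keep $m=3d+3$ fixed, and induct on the dimension of $T$. The tensor $\delta T$ is $m$-large and has no unmarked components. Its values are zero, because test theories are closed under the $R$-matrix action. So $\delta T=0$ by induction.

By (P1), $T$ is a functional on the image of the cohomology of the compactified moduli spaces in that of the open ones. It kills all multiples of $\psi$ classes. Every connected component occurring in $T$ has genus zero or genus at least $m$. In genus zero that image is $H^0$, and in genus at least $m$ we apply (P2). Thus $T$ is determined by its pairings with products of $\kappa$ monomials on the components.

Suppose $T\ne0$. Among the partitions of the markings into connected components that occur in $T$, choose one that is finest. Take a direct sum of rank one test theories with independent parameters, one for each block, and insert the corresponding idempotent at the markings of each block. Only the chosen partition contributes. The powers of the norms separate the genera, and the parameters $s_i$ separate the $\kappa$ monomials. So the value of $T$ is nonzero for generic parameters, a contradiction. ∎

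### A.2. Lemma 6.2

Fix a monomial order, and write $f_\nu=\prod_if_{\nu_i}$ for a partition $\nu$. Call a partition $\nu$ of $n$ **good** if $f_\nu$ is the leading monomial of a $\lceil(\frac32+\varepsilon)n\rceil$-admissible polynomial.

*Step 1: most compositions are good.* Suppose $\ell^2\le\varepsilon n/12$. We show that the proportion of compositions of $n$ into $\ell$ positive parts that are not good is at most
$$n(1-\varepsilon/3)^\ell.\tag{A.1}$$

Consider polynomials of degree $n$ whose monomials have at most $\ell$ factors. Under (5.1), they become polynomials with at most $\ell$ factors in the $\alpha_i,\beta_i$. The sizes of $1,\beta_0,\alpha_1,\beta_1,\dots$ are the numbers $\lfloor3j/2\rfloor\ge(3j-1)/2$ for $j=0,1,2,\dots$. So the number of admissibility conditions is at most the number of multisets of $\ell$ nonnegative integers with sum at most
$$m=(1-2\varepsilon/3)n+\ell/3.$$
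Adding $0,1,\dots,\ell-1$ to the elements of a multiset makes them distinct. This bounds the number of conditions by $(m+2\ell^2)^\ell/\ell!^2$.

At most this many monomials fail to be leading monomials. Hence at most $(m+2\ell^2)^\ell/\ell!$ compositions are not good. The total number of compositions is at least $(n-\ell)^{\ell-1}/(\ell-1)!$. Since $(m+2\ell^2)/(n-\ell)\le1-\varepsilon/3$, this proves (A.1).

*Step 2: random partitions.* We use the conditioning method of [Fr]. Put $\xi=\pi/\sqrt{6d}$. For $j,k\ge1$, let $n_{j,k}$ be independent Poisson variables with means $\exp(-jk\xi)/j$. Let $\nu^{(j)}$ be the partition with $n_{j,k}$ parts equal to $k$, and define $\mu$ by
$$f_\mu=\prod_{j\ge1}\big(f_{\nu^{(j)}}\big)^j.$$
The multiplicities $\sum_jj\,n_{j,k}$ of $\mu$ are independent geometric variables with ratios $\exp(-k\xi)$. So, conditioned on $|\mu|=d$, the partition $\mu$ is uniform. By the Hardy–Ramanujan formula, the event $|\mu|=d$ has probability at least $d^{-C}$. We may therefore discard any event of unconditioned probability at most $\exp(-c\sqrt d)$, where $c>0$ depends only on $\varepsilon$ and $\rho$. Call such an event **negligible**.

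It is negligible that $\mu$ has a part larger than $\rho d$. Next, let $j_0=\lceil10/\varepsilon\rceil$ and $X=\sum_{j>j_0}j\,|\nu^{(j)}|$. The expectation of $\exp(\xi X/2)$ is at most
$$\exp\Big(\sum_{j>j_0}\frac1j\sum_{k\ge1}\exp(-jk\xi/2)\Big)\le\exp\Big(\frac2{j_0\xi}\Big).$$
By Markov's inequality, it is negligible that $X>\varepsilon d/2$.

For $j\le j_0$, the parts of $\nu^{(j)}$ are the first terms of a sequence of independent geometric variables with ratio $\exp(-j\xi)$. Their number is Poisson with mean at most $1/\xi$. Cut each sequence into consecutive groups of length $\ell=\lfloor\rho\sqrt d/2\rfloor$.

By Chernoff bounds, outside a negligible event only boundedly many groups are needed, and each of them has sum between $\ell/(2j_0\xi)$ and $2\ell/\xi\le\rho d$. For small $\rho$, these sums $n$ satisfy $\ell^2\le\varepsilon n/12$. Given its sum, a group is a uniform composition. By (A.1), it is negligible that one of these groups is not good. The parts of the incomplete last groups contribute at most $j_0^2\rho d\le\varepsilon d/2$ to $|\mu|$, again for small $\rho$.

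*Step 3: conclusion.* For all but a fraction $\exp(-c\sqrt d)$ of the partitions $\mu$ of $d$, we have written $f_\mu$ as a product of two kinds of factors, each of degree at most $\rho d$:

- boundedly many good monomials;
- single variables $f_k$, of total degree at most $\varepsilon d$.

Each $f_k$ is $3k$-admissible. So $f_\mu$ is the leading monomial of a product of admissible polynomials with $2g_i\ge3d_i$ and
$$\sum g_i\le\big(\tfrac32+\varepsilon\big)d+\tfrac32\varepsilon d+O(1)\le\big(\tfrac32+3\varepsilon\big)d.$$
Products with distinct leading monomials are linearly independent. ∎
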